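\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\KO}{\mathbb{K}\mathcal{O}_n}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\spr}{spr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The $q$-CCR deform inside one Cuntz--Toeplitz algebra]{The $q$-commutation relations deform inside one Cuntz--Toeplitz algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kuzmin proved that for $-1<q<1$ the Fock representation of the relations
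\[ a_i^*a_j=\delta_{ij}1+q\,a_ja_i^*,\qquad i,j=1,\ldots,n, \]
generates a $C^*$-algebra isomorphic to the Cuntz--Toeplitz algebra. We give a short proof which uses neither $K$-theory nor classification. An ordinary differential equation changes $q$ and moves the generators, but leaves the algebra they generate unchanged. The proof applies to every bounded representation and to every braided Wick algebra with $\norm{T}<1$. It therefore also identifies the universal $C^*$-algebra and shows that its Fock representation is faithful.
\end{abstract}

\tableofcontents

\section{Introduction}

When a $C^*$-algebra is given by generators and polynomial relations, one would like to know how much it remembers of the coefficients of those relations. A natural class in which to ask this is that of the Wick algebras of J{\o}rgensen, Schmitt and Werner \cite{jsw}.

Let $\cH=\mathbb{C}^n$ have orthonormal basis $e_1,\ldots,e_n$, and let $T$ be a self-adjoint operator on $\cH^{\otimes2}$, written as $T(e_j\otimes e_k)=\sum_{i,l}T_{ij}^{kl}\,e_i\otimes e_l$. The Wick algebra $W(T)$ is the unital $*$-algebra with generators $a_1,\ldots,a_n$ and relations
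\[ a_i^*a_j=\delta_{ij}1+\sum_{k,l}T_{ij}^{kl}\,a_la_k^*. \]
One calls $T$ braided if $(T\otimes1)(1\otimes T)(T\otimes1)=(1\otimes T)(T\otimes1)(1\otimes T)$. If $T$ is braided and $\norm{T}<1$, then $W(T)$ has a universal $C^*$-algebra $\mathcal{W}(T)$ and a bounded Fock representation $\pi_F$ \cite{bs94,jsw}. For $T=0$ the generators are isometries with orthogonal ranges, and $\mathcal{W}(0)$ is the Cuntz--Toeplitz algebra $\KO$. The following stability problem is stated in \cite[Conjecture 1.1]{kuz}, where it is attributed to \cite{jsw2}.

\begin{conjecture}\label{conj}
$\mathcal{W}(T)\simeq\KO$ for every self-adjoint braided $T$ with $\norm{T}<1$.
\end{conjecture}

The best-known example is $q$ times the tensor flip, which gives the $q$-canonical commutation relations ($q$-CCR) of \cite{bs91},
\[ a_i^*a_j=\delta_{ij}1+q\,a_ja_i^*. \]
As in \cite{kuz}, we write $\beth_q$ for the $C^*$-algebra generated by their Fock representation. Our purpose is to give an elementary proof of the main theorem of \cite{kuz}.

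\begin{theorem}[Kuzmin]\label{main}
For all $n\ge1$ and $-1<q<1$ one has $\beth_q\simeq\beth_0\simeq\KO$.
\end{theorem}

The argument uses only that the flip is a self-adjoint braided contraction, and it works in any representation. So it also proves the following.

\begin{theorem}\label{universal}
Conjecture \ref{conj} holds. Moreover, for every $T$ as in the conjecture, $\pi_F$ is faithful on $\mathcal{W}(T)$.
\end{theorem}

Theorem \ref{main} was obtained for $|q|<\sqrt2-1$ in \cite{jsw2}, together with faithfulness of $\pi_F$, by solving a fixed point equation for the deformed generators inside $\KO$. Dykema and Nica \cite{dn} reached $|q|\le0.44$ and embedded $\KO$ in $\beth_q$ for all $|q|<1$. Kennedy and Nica \cite{kn} found an embedding in the opposite direction.

The only proof for all $|q|<1$ that we know of is Kuzmin's. It shows that the gauge-invariant part of $\beth_q/\mathbb{K}$ is UHF, using an approximately inner flip, quasidiagonality and perturbation theory. It then writes $\beth_q/\mathbb{K}$ as a crossed product, and applies the Kirchberg--Phillips theorem and the Gabe--Ruiz classification of extensions. Faithfulness of $\pi_F$ is left open there, and we are not aware of an earlier proof of Theorem \ref{universal}.

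Apart from the existence of the Fock representation, the proof below needs two classical results, the Picard--Lindel\"of theorem and the uniqueness theorem of Coburn and Cuntz. Several of its ideas are borrowed. Looking for the deformed generators inside a fixed algebra is the idea of \cite{jsw2}. Lemma \ref{zagier} is Zagier's factorization \cite{zag} in the form of \cite[Lemma 4.1]{dn}, and Lemma \ref{wick} is the usual Wick ordering formula \cite{jsw,jps}; we include their proofs. In the Fock representation of $q$-CCR, the upper bound in Proposition \ref{compare} is an inequality of Bo\.zejko \cite{boz}, and our operator $\Psi$ is a version of the shift $x\mapsto1\otimes x$ used in \cite[Section 4]{kuz}. Integrating a solution of the linearized problem is Moser's method \cite{moser}. For flows of generators in free probability, see \cite{voi,shl}. What we add is the product formula \eqref{product}, which controls the linearized relations for all $|q|<1$, and the resulting equation \eqref{ode}.

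\section{Setup}

From now on $T$ is a self-adjoint braided operator with $\norm{T}\le1$, and we study the relations of $W(qT)$ for $-1<q<1$. For Theorem \ref{main}, take $T$ to be the flip. In estimates we fix $0<r<1$ and assume $|q|\le r$. The constants $\alpha,M,\beta,\Lambda$ below depend only on $r$.

\begin{definition}[Rows]
Let $\cK\neq0$ be a Hilbert space and $\cR=\mathbb{B}(\cH\otimes\cK,\cK)$. We call $x\in\cR$ a row, with entries $x_i\in\mathbb{B}(\cK)$ given by $x_iv=x(e_i\otimes v)$. The unital $C^*$-algebra generated by the entries is denoted $C^*(x)$.
\end{definition}

We write $1_m$ for the identity of $\cH^{\otimes m}$, and $1\otimes x$ for $1_1\otimes x$. An operator $Q$ on $\cH^{\otimes m}$ acts on any longer tensor product through the first $m$ factors. With this convention $Q$ commutes with $1_m\otimes x$ and $1_m\otimes x^*$ for every row $x$. We put $T_i=1_{i-1}\otimes T$.

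\begin{definition}[$q$-rows]
For rows $x,y$ let
\[ N(x,y)=(1\otimes x)\,T\,(1\otimes y^*)\in\mathbb{B}(\cH\otimes\cK), \]
so that $N(x,y)^*=N(y,x)$. A row $a$ is a $q$-row if
\begin{equation}\label{rel}
a^*a=1+qN(a,a).
\end{equation}
\end{definition}

The $(i,j)$ entry of $N(x,y)$ is $\sum_{k,l}T_{ij}^{kl}x_ly_k^*$, which for the flip is $x_jy_i^*$. Thus $q$-rows are exactly the bounded representations of $W(qT)$. Equation \eqref{rel} gives $\norm{a}^2\le1+r\norm{a}^2$, so
\[ \norm{a}\le\alpha:=(1-r)^{-1/2}. \]

\begin{definition}[Symmetrizers]
Put $C_0=1$, $C_m=T_1T_2\cdots T_m$, and on $\cH^{\otimes m}$ define
\[ R_m=\sum_{k=0}^{m-1}q^kC_k,\qquad \widetilde R_m=\sum_{k=0}^{m-1}q^k\,T_{m-k}\cdots T_{m-1},\qquad P_m=\sum_{\sigma\in S_m}q^{\mathrm{inv}(\sigma)}T_\sigma . \]
Here empty products are $1$, $P_0=1$, and $T_\sigma$ is the product of the $T_i$ along a reduced word for $\sigma$. By the braid relation it does not depend on the word.
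\end{definition}

Since $T_\sigma^*=T_{\sigma^{-1}}$, the operator $P_m$ is self-adjoint. Sorting permutations into cosets of the stabilizer of $1$, or of $m$, gives the familiar factorizations
\begin{equation}\label{factor}
P_m=(1\otimes P_{m-1})R_m=\widetilde R_mP_{m-1}.
\end{equation}
The braid relation gives $C_mT_i=T_{i+1}C_m$ for $i<m$. Hence
\begin{equation}\label{shift}
C_mQ=(1\otimes Q)C_m\qquad\text{for } Q\in C^*(1,T_1,\ldots,T_{m-1})\subset\mathbb{B}(\cH^{\otimes m}).
\end{equation}

\begin{lemma}[Zagier's estimate]\label{zagier}
For all $m\ge1$ the operators $R_m$ and $\widetilde R_m$ are invertible, and
\[ \norm{R_m^{-1}},\ \norm{\widetilde R_m^{-1}}\le M:=\prod_{k\ge1}\frac{1+r^k}{1-r^{k+1}}. \]
The operator $P_m$ is positive and invertible.
\end{lemma}

\begin{proof}
We have $R_{m+1}=R_m+q^mC_m=1+qT_1(1\otimes R_m)$. Together with \eqref{shift} this gives
\[ R_{m+1}(1-q^mC_m)=R_m-q^{m+1}T_1(1\otimes R_m)C_m=(1-q^{m+1}T_1C_m)R_m. \]
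Since $R_1=1$ and $\norm{T_i}\le1$, the claim for $R_m$ follows by induction. Replacing each $T_i$ by $T_{m-i}$ preserves the braid relations and turns $R_m$ into $\widetilde R_m^*$, so the same argument applies to $\widetilde R_m$. By \eqref{factor}, the self-adjoint matrix $P_m$ is invertible for all $q\in(-1,1)$. It is continuous in $q$ and equals $1$ at $q=0$, so it is positive.
\end{proof}

\begin{definition}[Fock representation]
The Fock space is the Hilbert direct sum of the spaces $\cH^{\otimes m}$, $m\ge0$, with the inner products $\langle\xi,P_m\eta\rangle$. The vacuum $\Omega$ is a unit vector in $\cH^{\otimes0}$. The Fock representation $\pi_F$ sends $a_i$ to $L_i\colon\xi\mapsto e_i\otimes\xi$.
\end{definition}

By \cite{bs91,bs94,jsw}, $L=(L_1,\ldots,L_n)$ is a bounded $q$-row and $L^*\Omega=0$. We need nothing else about it. For the flip, $\beth_q=C^*(L)$.

\section{Description of the approach}

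\subsection{Step 1, the linearized relations}
Differentiating \eqref{rel} in $q$ leads to
\[ D+D^*=N(a,a),\qquad\text{where } D=a^*\dot a-qN(\dot a,a). \]
So it is enough to choose $\dot a$ with $D=\frac12N(a,a)$. For a row $x$ such that $x^*x$ is invertible, define a bounded linear operator $\Psi_x$ on $\cR$ by
\[ \Psi_x(b)=x(x^*x)^{-1}N(b,x). \]
Then
\begin{equation}\label{psi}
x^*\Psi_x(b)=N(b,x),
\end{equation}
so that $D=a^*(1-q\Psi_a)(\dot a)$. In Section \ref{sec:lower} we show that $a^*a$ is invertible for every $q$-row $a$. In Section \ref{sec:powers} we show that the powers of $\Psi_a$ are bounded. Hence $1-q\Psi_a$ is inverted by a Neumann series whenever $|q|<1$.

\subsection{Step 2, a path of generators}
Step 1 provides a vector field whose value at $x$ has entries in $C^*(x)$. A solution curve therefore cannot leave the algebra in which it starts. As it can be followed in both directions, the algebra is constant along the curve. This is done in Section \ref{sec:path}, using the following standard result.

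\begin{theorem}[Picard--Lindel\"of, {\cite[Chapter X]{die}}]\label{picard}
Let $E$ be a real Banach space and $V$ a $C^1$ map from an open subset of $\mathbb{R}\times E$ to $E$. Through each point of this subset passes a unique maximal solution of $\dot x=V(q,x)$, defined on an open interval.
\end{theorem}

\subsection{Step 3, identification at $q=0$}
A $0$-row consists of isometries with orthogonal ranges. In Section \ref{sec:iso} we apply the following theorem to it.

\begin{theorem}[Coburn \cite{cob} for $n=1$, Cuntz \cite{cun,cun2} for $n\ge2$]\label{cuntz}
Suppose that $s_i^*s_j=\delta_{ij}1$ for $i,j=1,\ldots,n$ and that $\sum_is_is_i^*\ne1$. Then the canonical surjection $\KO\to C^*(s_1,\ldots,s_n)$ is an isomorphism.
\end{theorem}

\section{Invertibility of $a^*a$}\label{sec:lower}

In this section and the next, $a$ is a $q$-row. Put $a^{(0)}=1$ and
\[ a^{(m)}=a(1\otimes a)\cdots(1_{m-1}\otimes a)\colon\cH^{\otimes m}\otimes\cK\to\cK. \]
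Thus $a^{(m)}=a(1\otimes a^{(m-1)})=a^{(m-1)}(1_{m-1}\otimes a)$.

\begin{lemma}[Wick ordering]\label{wick}
For $m\ge1$,
\[ a^*a^{(m)}=(1\otimes a^{(m-1)})B_m,\quad\text{where } B_m=R_m+q^m(1_m\otimes a)C_m(1_m\otimes a^*). \]
\end{lemma}

\begin{proof}
The case $m=1$ is \eqref{rel}. By \eqref{rel} again,
\[ 1_m\otimes a^*a=1+q(1_{m+1}\otimes a)T_{m+1}(1_{m+1}\otimes a^*), \]
and therefore
\[ B_m(1_m\otimes a)=(1_m\otimes a)\bigl(R_m+q^mC_m(1_m\otimes a^*a)\bigr)=(1_m\otimes a)B_{m+1}. \]
Multiplying the formula for $m$ on the right by $1_m\otimes a$ now gives the formula for $m+1$.
\end{proof}

\begin{proposition}\label{lower}
There is $\beta\ge1$ such that $\norm{v}\le\beta\norm{av}$ for all $v\in\cH\otimes\cK$. In particular, $a^*a$ is invertible.
\end{proposition}

\begin{proof}
Put $v_m=(1\otimes a^{(m-1)*})v$, so that $v_1=v$. The adjoint of Lemma \ref{wick}, applied to $v$, reads
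\[ a^{(m)*}av=R_m^*v_m+q^m(1_m\otimes a)C_m^*v_{m+1}. \]
By Lemma \ref{zagier},
\[ \norm{v_m}\le M\alpha^m\norm{av}+M\alpha r^m\norm{v_{m+1}}. \]
Iterating this $k$ times gives
\[ \norm{v}\le\sum_{m=1}^{k}M^m\alpha^{2m-1}r^{m(m-1)/2}\,\norm{av}+(M\alpha)^kr^{k(k+1)/2}\norm{v_{k+1}}. \]
As $k\to\infty$ the series converges, and the last term tends to $0$ because $\norm{v_{k+1}}\le\alpha^k\norm{v}$. Let $\beta$ be the sum of the series.
\end{proof}

\section{$\sup_m\norm{\Psi_a^m}<\infty$}\label{sec:powers}

Put $X_m=a^{(m)*}a^{(m)}$. By Proposition \ref{lower}, $X_m$ is invertible and $\norm{X_m^{-1}}\le\beta^{2m}$. Multiplying Lemma \ref{wick} on the left by $1\otimes a^{(m-1)*}$ gives
\begin{equation}\label{gram}
X_m=(1\otimes X_{m-1})B_m.
\end{equation}
This is the recursion \eqref{factor} for $P_m$, with $R_m$ replaced by the exponentially close operator $B_m$. The next proposition says that the errors do not accumulate.

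\begin{proposition}\label{compare}
There is $\Lambda$ such that the positive operators $G_m=P_m^{-1/2}X_mP_m^{-1/2}$ satisfy $\norm{G_m}\le\Lambda$ and $\norm{G_m^{-1}}\le\Lambda$ for all $m$.
\end{proposition}

\begin{proof}
Put $Z_m=X_mP_m^{-1}$, so that $Z_0=1$. By \eqref{gram} and the first factorization in \eqref{factor},
\begin{equation}\label{product}
Z_m=(1\otimes Z_{m-1})(1+E_m),\qquad E_m=(1\otimes P_{m-1})(B_m-R_m)P_m^{-1}.
\end{equation}
By \eqref{shift} and the second factorization in \eqref{factor},
\[ (1\otimes P_{m-1})C_mP_m^{-1}=(1\otimes P_{m-1}P_m^{-1})C_m=(1\otimes\widetilde R_m^{-1})C_m. \]
Since $1\otimes P_{m-1}$ and $P_m^{-1}$ act on the first $m$ factors, it follows that
\[ E_m=q^m(1_m\otimes a)(1\otimes\widetilde R_m^{-1})C_m(1_m\otimes a^*),\qquad \norm{E_m}\le\epsilon_m:=M\alpha^2r^m. \]
Hence $\norm{Z_m}\le\prod_{k\ge1}(1+\epsilon_k)$. Choose $m_0$ with $\epsilon_{m_0}<1$. For $m\le m_0$ we have $\norm{Z_m^{-1}}\le\norm{P_m}\norm{X_m^{-1}}\le m_0!\,\beta^{2m_0}$. Using \eqref{product} for $m>m_0$, we get for all $m$
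\[ \norm{Z_m^{-1}}\le m_0!\,\beta^{2m_0}\prod_{k>m_0}(1-\epsilon_k)^{-1}. \]
Let $\Lambda$ be the larger of these two bounds. The operators $G_m^{\pm1}$ are positive and similar to $Z_m^{\pm1}$. So their norms are the spectral radii of $Z_m^{\pm1}$, which are at most $\Lambda$.
\end{proof}

\begin{proposition}\label{powers}
$\norm{\Psi_a^m}\le\Lambda$ for all $m\ge0$.
\end{proposition}

\begin{proof}
First note that
\begin{equation}\label{dual}
aX_1^{-1}\bigl(1\otimes a^{(m-1)}X_{m-1}^{-1}\bigr)=a^{(m)}X_m^{-1}.
\end{equation}
Indeed, by \eqref{gram} and Lemma \ref{wick}, the left side multiplied on the right by $X_m$ is
\[ aX_1^{-1}(1\otimes a^{(m-1)})B_m=aX_1^{-1}a^*a(1\otimes a^{(m-1)})=a^{(m)}. \]
We claim that for every row $b$
\[ \Psi_a^m(b)=a^{(m)}X_m^{-1}\,(1_m\otimes b)\,C_m^*\,(1\otimes a^{(m)*}). \]
This is trivial for $m=0$. If it holds for $m-1$, then $\Psi_a^m(b)$ equals
\[ aX_1^{-1}\bigl(1\otimes a^{(m-1)}X_{m-1}^{-1}\bigr)(1_m\otimes b)(1\otimes C_{m-1}^*)(1_2\otimes a^{(m-1)*})\,T_1\,(1\otimes a^*). \]
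Now $T_1$ commutes with $1_2\otimes a^{(m-1)*}$, and $(1\otimes C_{m-1}^*)T_1=C_m^*$. So \eqref{dual} gives the claim for $m$.

By \eqref{shift}, $P_m^{-1/2}C_m^*=C_m^*(1\otimes P_m^{-1/2})$. Inserting $P_m^{1/2}P_m^{-1/2}$ after $X_m^{-1}$, we obtain
\[ \Psi_a^m(b)=\bigl(a^{(m)}X_m^{-1}P_m^{1/2}\bigr)\cdot(1_m\otimes b)C_m^*\cdot\bigl(1\otimes P_m^{-1/2}a^{(m)*}\bigr). \]
The first factor has norm $\norm{G_m^{-1}}^{1/2}$, the second has norm at most $\norm{b}$, and the third has norm $\norm{G_m}^{1/2}$. Proposition \ref{compare} finishes the proof.
\end{proof}

\section{A path of generators}\label{sec:path}

Writing $\spr$ for the spectral radius, let
\[ \cU=\{(q,x)\in(-1,1)\times\cR:\ x^*x\text{ is invertible and }|q|\spr(\Psi_x)<1\}. \]
This set is open, because $x\mapsto\Psi_x$ is norm continuous and $\spr$ is upper semicontinuous. On $\cU$ consider the equation
\begin{equation}\label{ode}
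\dot x=V(q,x),\qquad V(q,x)=\tfrac12(1-q\Psi_x)^{-1}\Psi_x(x)=\tfrac12\sum_{m\ge1}q^{m-1}\Psi_x^m(x).
\end{equation}
The map $V$ is composed of bounded real-multilinear maps and inversions, so it is smooth in the real sense. By Propositions \ref{lower} and \ref{powers}, if $a$ is a $q$-row and $|q|\le r$, then
\begin{equation}\label{bound}
(q,a)\in\cU\qquad\text{and}\qquad\norm{V(q,a)}\le\frac{\Lambda\alpha}{2(1-r)}.
\end{equation}

\begin{theorem}\label{path}
Let $|q_0|<1$ and let $a$ be a $q_0$-row. There is a norm continuous path of rows $x(q)$, $-1<q<1$, with $x(q_0)=a$, such that for every $q$ the row $x(q)$ is a $q$-row and $C^*(x(q))=C^*(a)$.
\end{theorem}

\begin{proof}
Let $x\colon I\to\cR$ be the maximal solution of \eqref{ode} with $x(q_0)=a$.

\emph{The relations are preserved.} By \eqref{psi} and \eqref{ode},
\[ D:=x^*\dot x-qN(\dot x,x)=x^*(1-q\Psi_x)(\dot x)=\tfrac12x^*\Psi_x(x)=\tfrac12N(x,x). \]
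Since $N(x,x)$ is self-adjoint,
\[ \frac{d}{dq}\bigl(x^*x-qN(x,x)\bigr)=D+D^*-N(x,x)=0. \]
So $x(q)$ is a $q$-row for every $q\in I$.

\emph{The solution is global.} Suppose that $I$ has an endpoint $q_*\in(-1,1)$. By \eqref{bound}, $\dot x$ is bounded between $q_0$ and $q_*$, so $x(q)$ has a norm limit $x_*$ as $q\to q_*$. This limit is a $q_*$-row, hence $(q_*,x_*)\in\cU$. The solution through $(q_*,x_*)$ then extends $x$, contrary to maximality. Thus $I=(-1,1)$.

\emph{The algebra is constant.} Fix $q_1\in I$ and put $A=C^*(x(q_1))$. Let $\cR_A\subset\cR$ be the closed subspace of rows with entries in $A$. If $(q,y)\in\cU$ and $y\in\cR_A$, then $(y^*y)^{-1}\in M_n(A)$. So $\Psi_y$ preserves $\cR_A$, and the series in \eqref{ode} shows that $V(q,y)\in\cR_A$.

The set $\{q\in I:x(q)\in\cR_A\}$ is closed in $I$ and contains $q_1$. It is also open, by the existence part of Theorem \ref{picard} in $\cR_A$ and the uniqueness part in $\cR$. Hence $C^*(x(q))\subset C^*(x(q_1))$ for all $q$. Since $q_1$ was arbitrary, all these algebras coincide.
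\end{proof}

\section{$\beth_q\simeq\beth_0$}\label{sec:iso}

\begin{theorem}\label{final}
Let $|q_0|<1$ and let $a$ be a $q_0$-row. Let $\pi$ be a unital representation of $C^*(a)$ in which some vector $v\ne0$ satisfies $\pi(a_i)^*v=0$ for all $i$. Then $C^*(a)\simeq\KO$ and $\pi$ is faithful.
\end{theorem}

\begin{proof}
Let $x(q)$ be the path from Theorem \ref{path}, and put $s=x(0)$. Then $s_i^*s_j=\delta_{ij}1$ and $C^*(s)=C^*(a)$. The elements
\[ p(q)=1-x(q)\bigl(x(q)^*x(q)\bigr)^{-1}x(q)^* \]
form a norm continuous path of projections in $C^*(a)$. The function $\norm{\pi(p(q))}$ is continuous and takes values in $\{0,1\}$, so it is constant. It equals $1$, because $\pi(p(q_0))v=v$. At $q=0$ this says that $\sum_i\pi(s_i)\pi(s_i)^*\ne1$. By Theorem \ref{cuntz}, the composition of the surjections
\[ \KO\longrightarrow C^*(s)=C^*(a)\xrightarrow{\ \pi\ }\pi(C^*(a)) \]
is an isomorphism. Hence each of them is an isomorphism.
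\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be the flip and apply Theorem \ref{final} with $a=L$, $\pi=\mathrm{id}$ and $v=\Omega$. This gives $\beth_q\simeq\KO$ for every $|q|<1$, including $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
A self-adjoint braided operator of norm less than $1$ has the form $qT$, where $0\le q<1$ and $T$ is a self-adjoint braided contraction. Represent $\mathcal{W}(qT)$ faithfully and unitally on a Hilbert space. Apply Theorem \ref{final} to the row of its generators, with $\pi=\pi_F$ and $v=\Omega$.
\end{proof}

\end{document}
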